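\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\on}{\operatorname}
\newcommand{\bA}{\mathbb A}\newcommand{\bC}{\mathbb C}
\newcommand{\bG}{\mathbb G}\newcommand{\bL}{\mathbb L}
\newcommand{\bP}{\mathbb P}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
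\newcommand{\Hom}{\on{Hom}}\newcommand{\Ext}{\on{Ext}}
\newcommand{\RHom}{\on{RHom}}\newcommand{\uRHom}{\underline{\on{RHom}}}
\newcommand{\sHom}{\mathcal Hom}\newcommand{\sEnd}{\mathcal End}
\newcommand{\Nilp}{\on{Nilp}}\newcommand{\Nat}{\on{Nat}}
\newcommand{\Quot}{\on{Quot}}\newcommand{\Gr}{\on{Gr}}
\newcommand{\GL}{\on{GL}}\newcommand{\gr}{\on{gr}}
\newcommand{\mult}{\on{mult}}\newcommand{\id}{\on{id}}
\newcommand{\md}{\text{-}\mathrm{mod}}

\begin{document}
\title{Geometric Langlands for integrable systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\to B$ be a conical algebraic integrable system over $\bC$, with $X$ smooth of dimension $2d$, and let $\cA$ be a graded quantization of $X$ in which the Hamiltonians still commute. Write $\cA\md$ for the category of coherent modules at $\hbar=1$. We construct a normal algebraic space $Y$ of dimension $2d$, a twisted noncommutative crepant resolution $\cR$ of $Y$, and an equivalence between $D^b(\cA\md)$ and $D^b(\cR\md)$. It takes modules with nilpotent singular support to modules of finite length. No condition is imposed on the singular fibers, and no reductive group is involved. This extends the Fourier transform of Laumon and Rothstein from cotangent bundles of abelian varieties to all conical integrable systems.
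\end{abstract}
\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

\subsection{Geometric Langlands duality without a group}
The de Rham geometric Langlands correspondence, now a theorem \cite{GLC}, describes modules over a quantization of the Hitchin system by coherent sheaves on a commutative space. Bezrukavnikov--Braverman \cite{BB} and Chen--Zhu \cite{CZ} showed that in characteristic $p$, and away from the discriminant, such a description comes from a twisted Fourier--Mukai transform along the fibers. Arinkin \cite{A2} obtained a similar transform for quantized families of abelian varieties, with $\hbar$ formal.

These results suggest that integrability is what makes the correspondence exist; see also \cite{Ko,KoS}. However, their proofs stop at the singular fibers and do not apply at $\hbar=1$ in characteristic zero, while \cite{GLC} uses the group throughout. The purpose of this paper is to show that integrability alone produces an equivalence, in characteristic zero and over the whole base.

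\begin{dfn}\label{def}
A \emph{conical integrable system} is a smooth connected symplectic variety $X$ of dimension $2d>0$ over $\bC$ with a $\bG_m$-action, such that
\begin{enumerate}
\item the symplectic form has weight $m>0$, and $\cO(X)$ is finitely generated and non-negatively graded, with $\cO(X)_0=\bC$;
\item the map $\pi:X\to B:=\on{Spec}\cO(X)$ is projective, its fibers have dimension $d$, and its general fiber is Lagrangian.
\end{enumerate}
We call $\Lambda=\pi^{-1}(0)$ the \emph{nilpotent cone}. A \emph{quantum integrable system} is such an $X$ together with a graded quantization $\cO_\hbar$ (see \S\ref{modules}) satisfying
\begin{enumerate}
\item[(Q)] for general $b\in B$, the sheaf $\cO_{X_b}$ is the reduction of a coherent $\cO_\hbar$-module without $\hbar$-torsion.
\end{enumerate}
\end{dfn}

Condition (Q) holds if $d$ algebraically independent functions on $X$ lift to commuting sections $\hat H_i$ of $\cO_\hbar$. Indeed, for general constants $c_i$ the Koszul complex of the $\hat H_i-c_i$ quantizes a disjoint union of smooth fibers.

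Let $\cA\md$ be the category of coherent modules over the quantization at $\hbar=1$, and let $\Nilp\subset\cA\md$ consist of the modules supported on $\Lambda$. Our main result is the following.

\begin{thm}\label{main}
For every quantum integrable system there are a normal, irreducible, separated algebraic space $Y$ of finite type and dimension $2d$, a coherent sheaf of $\cO_Y$-algebras $\cR$, and an equivalence
\[\bL:D^b(\cA\md)\simeq D^b(\cR\md)\]
with the derived category of coherent $\cR$-modules. They have the following properties.
\begin{enumerate}
\item $\bL$ identifies $\Nilp$ with the abelian category of $\cR$-modules of finite length. The points of $Y$ are in bijection with the blocks of $\Nilp$.
\item $\cR$ is a twisted noncommutative crepant resolution of $Y$. That is, it is generically Azumaya with center $\cO_Y$, and its completion at each point is a symmetric Cohen--Macaulay order of global dimension $2d$.
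\item $\cR$ is Azumaya exactly over the smooth locus of $Y$. The space $Y$ is Gorenstein, has rational singularities, and contains no complete curve.
\end{enumerate}
\end{thm}

If $X=T^*A$ for an abelian variety $A$, then $\cA\md$ is the category of coherent $\mathcal D$-modules on $A$, and an equivalence of this form is due to Laumon \cite{La} and Rothstein \cite{Ro}. The case of the Painlev\'e VI system was studied in \cite{A1}. The theorem applies to the moduli spaces of stable Higgs bundles of coprime rank and degree, for which (Q) follows from \cite{BD}. It also applies to any parabolic, irregular or Calogero--Moser system that satisfies Definition \ref{def}.

Earlier work across the discriminant mostly relies on spectral curves. This is the case for Arinkin's autoduality \cite{A3}, for its application in characteristic $p$ \cite{Groe}, and for Toda's extension beyond the elliptic locus \cite{To}. For general classical systems with integral fibers, Arinkin and Fedorov \cite{AF} constructed a partial transform; see also \cite{MSY}. Noncommutative crepant resolutions were introduced in \cite{VdB}, and the quasi-BPS categories of \cite{PT} play a similar role for Higgs bundles.

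\subsection{Summary of the construction}
There is no dual group to tell us what $Y$ should be, so we build it out of $\cA$-modules.

The first step is to produce eigenmodules. We quantize the line bundles of degree zero on the smooth fibers, take their closure in a quantum Quot scheme, and use the $\bG_m$-action to pass to $\hbar=1$. This imitates the passage from Higgs bundles to connections in \cite{Si}. After resolving singularities we get a smooth variety $T$, a family of modules $\cF_t\in\Nilp$ indexed by $t\in T$, and adjoint functors
\[\Phi:D^b(\cA\md)\rightleftarrows D^b(T):\Psi,\qquad \Psi(\bC_t)=\cF_t.\]

The second step is where quantization makes the problem easier than its classical limit. Sheaves on a singular fiber move in complete families. But $\Nilp$ has finite length, and we deduce that its simple objects cannot do so. This leads to the following statement.

\begin{thm}\label{contraction}
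There is a proper morphism $f:T\to Y$ onto a normal separated algebraic space of finite type, with $f_*\cO_T=\cO_Y$, whose fibers are the maximal complete connected subvarieties of $T$. The Jordan--H\"older constituents of $\cF_t$ depend only on $f(t)$.
\end{thm}

The third step is a Plancherel theorem. By the second step, the transform of an eigenmodule is supported over finitely many points of $Y$. The homological argument of \cite{BKR,BM} then gives orthogonality for general eigenmodules. The Calabi--Yau property of $\cA$ turns this generic statement into a global one.

\begin{thm}\label{plancherel}
The unit $\eta:\id\to\Psi\Phi$ has a natural left inverse.
\end{thm}

In the last step we put $\cR=f_*\sEnd(\cV)$ for a tautological bundle $\cV$ on $T$. Theorem \ref{plancherel} exhibits the algebra governing $\Nilp$ as a direct summand of the completion of $\cR$. The complement is torsion, and therefore zero.

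\subsection{The Langlands transform}
Several familiar features of the geometric Langlands correspondence thus hold for every quantum integrable system. Perfect complexes on $Y$ act on $D^b(\cA\md)$, and $\cF_t$ is an eigenobject with eigenvalue $f(t)$. Every simple nilpotent module is a constituent of some $\cF_t$, and every block has finitely many simple objects. The module $\cF_t$ is simple if and only if $Y$ is smooth at $f(t)$. If all $\cF_t$ are simple, then $D^b(\cA\md)$ is the derived category of twisted sheaves on a smooth algebraic space.

Let us also say what is not proved. We do not show that $Y$ is a scheme. The phase space $X$ has to be a variety, so the full stack of Higgs bundles is not covered. For Hitchin systems we expect $Y$ to be a coarse moduli space of local systems for the dual group, but we do not prove this.

\subsection{Structure of the article}
In \S\ref{QIS} we establish the properties of $\cA\md$ that will be needed.

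In \S\ref{eigen} we construct the family $\cF$ and the functors $\Phi$ and $\Psi$.

In \S\ref{dual} we prove Theorem \ref{contraction}, and in \S\ref{Pl} we prove Theorem \ref{plancherel}.

In \S\ref{Main} we deduce Theorem \ref{main}.

Appendix \ref{appA} treats algebraization in the presence of a contracting action. Appendix \ref{appB} constructs the quantum Quot scheme.

\subsection{Notations}
\subsubsection{Notations related to derived categories}
Derived categories carry their dg enhancements, and points are closed points. For a variety $T$, we write $D^b(T)$ for the bounded derived category of coherent sheaves, and $D_c(T)$ for the subcategory of objects with complete support.

\subsubsection{Notations related to categories of finite length}\label{gabriel}
Consider a $\bC$-linear abelian category with objects of finite length and finite dimensional $\Hom$'s. By \cite{Gab}, it is the category of finite dimensional discrete modules over a basic pseudocompact algebra $\Gamma$. Each simple object $S$ gives an idempotent $1_S\in\Gamma$ and an exact functor $\mult_S(M)=1_SM$, whose dimension is the multiplicity $[M:S]$. Every exact functor $V$ to finite dimensional vector spaces is isomorphic to $\bigoplus_SV(S)\otimes\mult_S$. If $V$ is faithful, it identifies the category with that of finite dimensional discrete modules over its algebra of natural endomorphisms $\Nat(V,V)$.

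\section{Quantum integrable systems}\label{QIS}
This section collects general facts. For background we refer to \cite{KS,BPW,BDMN}.

\subsection{Modules}\label{modules}
A \emph{graded quantization} is a sheaf $\cO_\hbar$ of flat complete $\bC[[\hbar]]$-algebras with $\cO_\hbar/\hbar=\cO_X$, whose commutator induces the Poisson bracket. It is equipped with a lift of the $\bG_m$-action, rational modulo each power of $\hbar$, for which $\hbar$ has weight $m$. Put $\cA=\cO_\hbar[u]/(u^m-\hbar)$, with $u$ of weight one.

A \emph{graded module} is an equivariant coherent left $\cA$-module. We define $\cA\md$ as the quotient of the category of graded modules by the $u$-torsion ones, and put $\cC=D^b(\cA\md)$. A \emph{lattice} of $M\in\cA\md$ is a graded module without $u$-torsion that represents $M$. Its reduction modulo $u$ is denoted by $\gr M$. The support of $\gr M$ does not depend on the lattice.

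The cohomology of a coherent sheaf on $X$ is finitely generated over $\cO(B)$. For an equivariant sheaf its weights are therefore bounded below. Hence, in each weight, the complexes $\RHom(M,M'/u^n)$ for lattices $M,M'$ stabilize as $n$ grows. The stable values form a complex of graded $\bC[u]$-modules. It specializes to $\RHom_X(\gr M,\gr M')$ at $u=0$ and to $\RHom_\cC(M,M')$ at $u=1$.

Fix an equivariant very ample line bundle $\cL$ on $X$.

\begin{lem}\label{ample}
For every $j$, the bundle $\cL^{-j}$ lifts to a locally free graded module $P_j$. Given $M\in\cA\md$, for $j\gg0$ the module $M$ is a quotient of a finite sum of copies of $P_j$, and $\Ext^{>0}(P_j,M)=0$.
\end{lem}
\begin{proof}
The obstructions to lifting lie in the parts of $H^2(X,\cO_X)$ of negative weight. These vanish, because the local cohomology of $\cO_X$ along each Bia\l ynicki-Birula stratum has non-negative weights. The remaining claims follow from Serre's theorems for $\gr M$ and Nakayama's lemma.
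\end{proof}

We take $P_0=\cA$. By the lemma, every object of $\cC$ has a bounded above resolution by sums of $P_j$ with $j$ as large as we wish. Since $X$ is smooth, the object is a direct summand of a finite piece of this resolution.

\subsection{The Calabi--Yau property}
\begin{prop}\label{CY}
The dg category $\cC$ is smooth, and its inverse dualizing bimodule is the diagonal bimodule shifted by $[-2d]$.
\end{prop}
\begin{proof}
Let $\cA^e=\cA\widehat\boxtimes\cA^{op}$, a sheaf on $X\times X$. As above, the $\cA^e$-module $\cA$ is a summand of a finite complex of modules $P_i\boxtimes P_j^\vee$. The K\"unneth formula holds for the graded $\RHom$'s, since it holds modulo $u$ and weights are bounded below. So $\cC$ is smooth, and its inverse dualizing bimodule has kernel $R\sHom_{\cA^e}(\cA,\cA^e)$.

This kernel is an invertible bimodule placed in degree $2d$. By \cite[Theorem 3]{Do}, on a smooth affine variety with trivial canonical bundle this bimodule is trivial if the formal Poisson structure of the quantization is unimodular. A nondegenerate Poisson structure is unimodular. Thus the central sections of the bimodule form a locally free module of rank one over the center of $\cA$, which is the constant sheaf $\bC[[u]]$. Since $X$ is irreducible, this module has a global generator, and we can choose it homogeneous.
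\end{proof}

\begin{lem}\label{adjoint}
Let $T$ be a smooth variety of dimension $n$, and let $\Psi:D^b(T)\to\cC$ be a dg functor with a left adjoint $\Phi$. Then $\Phi\otimes\omega_T[n-2d]$ is right adjoint to $\Psi$.
\end{lem}
\begin{proof}
Write $\cC=\on{Perf}A$ and $D^b(T)=\on{Perf}A'$ with $A,A'$ smooth. Then $\Psi=F\otimes_{A'}-$ for a bimodule $F$ which is perfect on each side. The left and right adjoints are given by the duals $F^l$ and $F^r$ of $F$ over $A'$ and over $A$ respectively. Let $A^!$ and $A'^!$ be the inverse dualizing bimodules. Computing the bimodule dual of $F$ one variable at a time, we get
\[A'^!\otimes_{A'}F^r\simeq\RHom_{A\otimes A'^{op}}(F,A\otimes A')\simeq F^l\otimes_AA^!.\]
Now $A^!$ acts as $[-2d]$, and $A'^!$ acts as $\otimes\,\omega_T^{-1}[-n]$.
\end{proof}

\subsection{Nilpotent modules}
Let $\cC_{nil}\subset\cC$ consist of the complexes with cohomology in $\Nilp$. By Lemma \ref{ample}, an object $M$ lies in $\cC_{nil}$ if and only if $\RHom(P_j,M)$ is finite dimensional for all $j$. For such $M$, Proposition \ref{CY} gives the functorial Serre duality (see \cite[Lemma 4.1]{Ke})
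\begin{equation}\label{serre}
\RHom(M,M')\simeq\RHom(M',M)^*[-2d],\qquad M'\in\cC.
\end{equation}

Let $\Lambda_i$ be the components of $\Lambda$. For $M\in\Nilp$, let $\mu_i(M)$ be the multiplicity of $\gr M$ along $\Lambda_i$. The \emph{Hilbert polynomial} of $M$ is
\[j\mapsto\chi\,\RHom(P_j,M)=\chi(X,\gr M\otimes\cL^j).\]
Both invariants are additive in $M$. By Gabber's theorem \cite{Ga}, the support of $\gr M$ is coisotropic. So $M\neq0$ implies that some $\mu_i(M)$ is positive. Hence \emph{$\Nilp$ has finite length}.

\begin{prop}\label{index}
The Hilbert polynomial of $M\in\Nilp$ depends only on the numbers $\mu_i(M)$.
\end{prop}
\begin{proof}
We pass to the analytic topology, and regard lattices as $\cO_\hbar$-modules. We use the index theorem of Kashiwara and Schapira \cite[Chapters 4 and 6]{KS}. It attaches to a coherent module supported on a closed set $\Sigma$ an Euler class in $H^{2d}_\Sigma(X,\bC((\hbar)))$, compatibly with restriction to open subsets. If the supports of two modules have compact intersection, the Euler characteristic of their $\RHom$ is given by a bilinear pairing of their Euler classes.

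So the Hilbert polynomial of $M$ is determined by the Euler class of $M$ in $H^{2d}_\Lambda(X,\bC((\hbar)))$. This group is the top homology of $\Lambda$, and the class can be written as $\sum_i\on{eu}_i(M)[\Lambda_i]$. If $\Lambda_i$ lies in the support of no nilpotent module, then $\on{eu}_i=0$.

Otherwise, take a small ball around a general point of $\Lambda_i$. In Darboux coordinates on it, choose a module $M'$ quantizing the structure sheaf of a Lagrangian that meets $\Lambda$ transversally in one point. The index theorem on the ball gives $\chi(M',M)=c_i\on{eu}_i(M)$, with $c_i$ independent of $M$. Reduction modulo $\hbar$ gives $\chi(M',M)=\pm m\,\mu_i(M)$. As $\mu_i$ is not identically zero, we have $c_i\ne0$. So $\mu_i(M)$ determines $\on{eu}_i(M)$.
\end{proof}

\section{The family of eigenmodules}\label{eigen}

\subsection{Families}
We use the \emph{contracting schemes} of Appendix \ref{appA}. Such a scheme $\cS$ has a $\bG_m$-action and a function $u$ of weight one. We write $\cS_0$ for the locus $u=0$, and use the roman letter $S$ for the locus $u=1$.

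Let $S'$ be a $\bC[u]$-scheme on which $u$ is nilpotent. A \emph{family} over $S'$ is a coherent $\cA\otimes_{\bC[u]}\cO_{S'}$-module on $X\times S'$ which is flat and properly supported over $S'$. A family over a contracting scheme $\cS$ is an equivariant compatible system of families over the subschemes $u^n=0$.

A point $t\in S$ extends to an equivariant section $\bA^1\to\cS$. The pullback of a family $\cF$ along it is a lattice with complete invariant support. So it defines a module $\cF_t\in\Nilp$.

Let $\cF'$ be another family, or a constant complex of graded modules. The direct images of $R\sHom(\cF',\cF)$ to the subschemes $u^n=0$ commute with base change. They are perfect, since they are so modulo $u$. By Lemma \ref{gaga} they come from an equivariant perfect complex $\uRHom(\cF',\cF)$ on $\cS$. Its fiber at $t\in S$ is $\RHom_\cC(\cF'_t,\cF_t)$.

Fix $r\geq1$. Let $\Quot^h$ be the scheme of quotients $G$ of $(\cL^{-1})^{r}$ with complete support and Hilbert polynomial $h$. For $l\gg0$, the $\cO(B)$-module $H^0(G\otimes\cL^l)$ defines a morphism
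\begin{equation}\label{chow}
\Quot^h\to\on{Sym}^{h(l)}B.
\end{equation}
It is proper by the valuative criterion, because $\pi$ is proper. The next proposition is proved in Appendix \ref{appB}.

\begin{prop}\label{quot}
For $l\gg0$ there is a contracting scheme $\cQ^h$, flat over $\bA^1$, with a $\GL_r$-action and a family of quotients $P_1^r\to\cF$, such that the following hold.
\begin{enumerate}
\item $\cQ^h_0$ is closed in $\Quot^h$. It contains every point that lifts to a quotient of $P_1^r$ without $u$-torsion, not necessarily graded.
\item The points of $Q^h$ are in bijection with the nilpotent quotients of $P_1^r$ in $\cA\md$ with Hilbert polynomial $h$.
\item $\uRHom(P_l,\cF)$ is a vector bundle. It is a quotient of $W^r\otimes\cO$ for a finite dimensional graded space $W$ of maps $P_l\to P_1$. If $\cK$ is the kernel, then $\cF$ is the cokernel of $P_l\otimes\cK\to P_1^r$. The resulting map $\cQ^h\to\Gr\times\bA^1$ to a Grassmannian is unramified.
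\end{enumerate}
\end{prop}

\subsection{The main component}\label{maincomp}
A general fiber $X_b$ is an abelian variety with trivial normal bundle. Let $h$ be its Hilbert polynomial, and put
\[r=h(1),\qquad e=r^2-1.\]
For $L\in\on{Pic}^0(X_b)$, the bundle $L\otimes\cL$ is a translate of $\cL|_{X_b}$. So a basis of its sections defines a point of $\Quot^h$. These points form an irreducible subset $\Pi$ of dimension $2d+e$. Since $\dim\Ext^1_X(L,L)\leq2d$, the tangent spaces of $\Quot^h$ along $\Pi$ have dimension at most $2d+e$. Hence the closure of $\Pi$ is a component of $\Quot^h$.

Suppose that $L$ is torsion. Then it comes from a local system of rank one and finite order on $X_b$. The quantization, and the module provided by (Q), extend uniquely to the \'etale site. Tensoring that module with the local system, we get a quantization of $L$. Sections of $L\otimes\cL$ lift to it, since $H^1(L\otimes\cL)=0$. Torsion points are Zariski dense, so $\Pi\subset\cQ^h_0$.

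Choose a component of $\cQ^h$ containing $\Pi$. By flatness it has dimension $2d+e+1$. Let $\cT$ be a projective $\bG_m\times\GL_r$-equivariant resolution of this component, and let $\cF$ denote the family on $\cT$. Since $\cT\setminus\cT_0\simeq T\times\bG_m$, the variety $T$ is smooth and irreducible of dimension $2d+e$. We fix a point $t_0\in\cT_0$ over $\Pi$.

\begin{lem}\label{support}
There is a proper morphism $b:(\cT_0)_{red}\to B$ such that the sheaf at $t\in\cT_0$ is supported in $\pi^{-1}(b(t))$.
\end{lem}
\begin{proof}
By \eqref{chow}, it suffices to show that this sheaf has connected support. If not, $\cF$ splits into two nonzero summands over every infinitesimal neighborhood of $t$. Then $H^0\uRHom(\cF,\cF)$ has generic rank at least two. But the sheaf at $t_0$ has only scalar endomorphisms. This contradicts semicontinuity.
\end{proof}

\subsection{The functors $\Phi$ and $\Psi$}
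Let $K$ be an equivariant perfect complex on $\cT$. By Lemma \ref{support}, the support of $\cF$ in $X\times\cT_0$ is proper over $X$. So the direct image of $\cF\otimes K$ to $X$ is a bounded complex with coherent cohomology. Passing to the quotients by $u$-torsion, we obtain a dg functor
\[\Psi:D^b(T)\to\cC,\qquad\Psi(\bC_t)=\cF_t.\]
The projection formula and Lemma \ref{gaga} give
\begin{equation}\label{proj}
\RHom(M,\Psi K)\simeq R\Gamma(T,\uRHom(M,\cF)\otimes K).
\end{equation}
Hence $\Phi(M):=\uRHom(M,\cF)^\vee|_T$ is left adjoint to $\Psi$. We write $\eta$ and $\epsilon$ for the unit and counit. By Lemma \ref{adjoint}, $\Psi$ has a right adjoint and $\Phi$ has a left adjoint, namely
\[\Psi^R=\Phi\otimes\omega_T[e],\qquad\Phi^L=\Psi(-\otimes\omega_T[e]).\]

\begin{lem}\label{compact}
We have $\Psi(D_c(T))\subset\cC_{nil}$ and $\Phi(\cC_{nil})\subset D_c(T)$.
\end{lem}
\begin{proof}
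The first inclusion follows from \eqref{proj}. Let $M$ be a lattice of a nilpotent module. The support of $\uRHom(M,\cF)$ meets $\cT_0$ inside the complete set $b^{-1}(0)$. By Lemma \ref{gaga}(4), this support is proper over $\bA^1$.
\end{proof}

\subsection{Constituents}
By Proposition \ref{index}, the nonzero quotients of the modules $\cF_t$ have only finitely many Hilbert polynomials $h'$.

\begin{lem}\label{regular}
There is $j_0$ such that $\Ext^{>0}(P_j,S)=0$ and $\Hom(P_j,S)\neq0$, for all $j\geq j_0$ and all constituents $S$ of all $\cF_t$.
\end{lem}
\begin{proof}
Write $S$ as the kernel of a surjection between two quotients of $\cF_t$, and give them the lattices induced from $P_1^r$. Embed $X$ in a projective space by $\cL$. Then $\gr S=K'/K$, where $K\subset K'\subset\cO(-1)^r$ are subsheaves whose Hilbert polynomials range over a finite set. Their Castelnuovo--Mumford regularity is bounded, and hence so is that of $\gr S$.
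\end{proof}

For $j\geq j_0$ we write $V_j=\Hom(P_j,-)$. This functor is exact and faithful on the Serre subcategory generated by the $\cF_t$. In particular $\cV_j:=\uRHom(P_j,\cF)|_T$ is a vector bundle. Its dual is $\cU_j:=\Phi(P_j)$.

Let $\Xi\subset T\times T$ be the set of pairs $(t,t')$ such that $\Ext^*(S,S')\neq0$ for some constituents $S$ of $\cF_t$ and $S'$ of $\cF_{t'}$. Let $\Xi_t\subset T$ be its fiber over $t$.

\begin{lem}\label{Xi}
The set $\Xi$ is closed, and is proper over each factor. The module $\cF_t$ is simple for general $t$.
\end{lem}
\begin{proof}
Choose $l$ large enough for all $h'$. In $\coprod_{h'}\cT\times_{\bA^1}\cQ^{h'}$, let $\cT^\sharp$ be the locus where the second quotient $\cF'$ of $P_1^r$ factors through the first. By Proposition \ref{quot}(3) it is the zero scheme of $\cK\to\uRHom(P_l,\cF')$. At $u=0$ it is closed in a relative Quot scheme over $\cT_0$. So $\cT^\sharp\to\cT$ is proper by Lemma \ref{gaga}(4). The points of $T^\sharp$ are the nonzero quotients of the modules $\cF_t$.

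Consider the support of $\uRHom(\cF'_1,\cF'_2)$ in $\cT^\sharp\times_{\bA^1}\cT^\sharp$. At $u=0$ it lies over $\cT_0\times_B\cT_0$, so it is proper over each copy of $\cT$. Its image in $T\times T$ is $\Xi$, because the quotients and the constituents of a module generate the same triangulated subcategory.

Finally, if $h'\neq h$, the coefficient of $j^d$ in $h'$ lies strictly between zero and that in $h$. A line bundle on $X_b$ has no quotient with such a Hilbert polynomial. So the image of this part of $\cT^\sharp$ is a closed subset of $\cT$ not containing $t_0$.
\end{proof}

\section{The dual space}\label{dual}
In this section we prove Theorem \ref{contraction}.

\subsection{Complete subvarieties of $T$}
The following lemma is the key use of quantization.

\begin{lem}\label{key}
Let $Z\subset T$ be complete and connected. The constituents of $\cF_t$, with their multiplicities, do not depend on $t\in Z$. Let $\Nilp_Z$ be the Serre subcategory they generate. Then $\Psi(K)$ has cohomology in $\Nilp_Z$ for every $K$ supported on $Z$.
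\end{lem}
\begin{proof}
Let $S\in\Nilp$ be simple, and let $g:Z'\to Z$ be a map from a smooth connected projective variety. By Lemma \ref{compact},
\[K\mapsto\mult_SH^0(\Psi(Rg_*K))\]
is a cohomological functor of finite type on $D^b(Z')$. Every such functor is representable \cite[Theorem 1.1]{BV}, so it has the form $H^0(Z',\cM\otimes K)$ with $\cM$ perfect. Evaluating on shifts of skyscrapers, we find that the derived fiber of $\cM$ at $z$ is concentrated in degree zero, and has dimension $[\cF_{g(z)}:S]$. So $\cM$ is a vector bundle, and the multiplicity is constant. If the multiplicity is zero, the functor vanishes. The lemma follows, since the objects $Rg_*K$ generate the category of complexes supported on $Z$.
\end{proof}

By the lemma, every complete connected subvariety through $t$ lies in $\Xi_t$. So the connected component $Z_t$ of $t$ in $\Xi_t$ is the largest such subvariety. The sets $Z_t$ partition $T$. We call them \emph{classes}.

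\subsection{Natural transformations}\label{nat}
Let $Z$ be a class. Denote its infinitesimal neighborhoods by $Z_n$ and its formal neighborhood by $\widehat T_Z$. For $K$ supported on $Z$ and $j\geq j_0$, we have
\[V_j(H^0\Psi K)=V_j(\Psi K)=\Hom(\cU_j,K)=\varinjlim_n\Hom(\cU_j\otimes\cO_{Z_n},K).\]
By Yoneda's lemma, the natural transformations $V_j\Psi\to V_{j'}\Psi$ on such complexes are the bundle maps $\cV_j\to\cV_{j'}$ over $\widehat T_Z$. So we have maps
\begin{equation}\label{rhoZ}
\rho_Z:\Nat(V_j|_{\Nilp_Z},V_{j'}|_{\Nilp_Z})\to H^0(\widehat T_Z,\sHom(\cV_j,\cV_{j'})).
\end{equation}
They are compatible with composition, and with the action of morphisms $P_{j'}\to P_j$.

\subsection{Local contractions}
We contract a class by means of Kronecker modules, as in \cite{AK}, and an \'etale slice.

\begin{prop}\label{local}
Let $Z$ be a class. There are an \'etale map $q:T'\to T$ whose image contains $Z$, and a proper map $\phi:T'\to Y'$ to an affine variety with $\phi_*\cO=\cO$, such that $q$ maps each fiber of $\phi$ bijectively onto a class.
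\end{prop}
\begin{proof}
Fix $t\in Z$. Let $S_i$ be the constituents of $\cF_t$, with multiplicities $m_i$.

\emph{Step 1: Kronecker modules.}
Put $j=j_0$. Choose $j'\gg0$ and a finite dimensional subspace $W'\subset\Hom(P_{j'},P_j)$. We can arrange that each map $W'\otimes V_j(S_i)\to V_{j'}(S_i)$ is surjective, and that its kernel $K_i$ gives a presentation
\[P_{j'}\otimes K_i\to P_j\otimes V_j(S_i)\to S_i\to0.\]
Let $\kappa(M)$ be the Kronecker module $W'\otimes V_j(M)\to V_{j'}(M)$. The presentation shows that
\begin{equation}\label{kron}
\Hom(S_i,M)=\Hom(\kappa S_i,\kappa M)\qquad\text{for all }M\in\Nilp.
\end{equation}
The bundles $\cV_j,\cV_{j'}$ define a map from $T$ to the stack $\mathfrak K$ of Kronecker modules. By \eqref{kron}, the point $x=\bigoplus\kappa(S_i)^{m_i}$ of $\mathfrak K$ has stabilizer $H=\prod\GL_{m_i}$.

\emph{Step 2: the slice.}
The infinitesimal change of bases at $x$ is given by maps
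\[\partial_{ik}:\Hom(V_jS_i,V_jS_k)\oplus\Hom(V_{j'}S_i,V_{j'}S_k)\to E_{ik}:=\Hom(W'\otimes V_jS_i,V_{j'}S_k).\]
Choose a complement $N_{ik}$ to the image of $\partial_{ik}$. Put $\mathfrak n=\bigoplus N_{ik}\otimes\Hom(\bC^{m_i},\bC^{m_k})$, a space of quiver representations. The morphism $[\mathfrak n/H]\to\mathfrak K$, $\nu\mapsto x+\nu$, is affine. It is \'etale at $0$, hence along the whole null cone. Let $q:T'\to T$ be the base change of its \'etale locus. There is a natural map $\phi:T'\to\mathfrak n/\!/H$.

We claim that $Z$ lifts to $\phi^{-1}(0)$. Let $\Gamma$ be the basic algebra of $\Nilp_Z$, with radical $J$. Choose isomorphisms $V_j\simeq\bigoplus V_j(S_i)\otimes\mult_{S_i}$, and similarly for $V_{j'}$, as in \S\ref{gabriel}. The structure map of $\kappa$ then takes the form $x+\nu$ with
\[\nu\in\textstyle\bigoplus E_{ik}\otimes1_{S_k}J1_{S_i}.\]
If we alter the isomorphisms by $1+\gamma$, where $\gamma$ has coefficients in $J^n$, then $\nu$ changes by $\partial\gamma$ modulo $J^{n+1}$. By successive approximation we may assume that $\nu\in\bigoplus N_{ik}\otimes1_{S_k}J1_{S_i}$. Now apply $\rho_Z$ and restrict to $Z$. We get vector bundles of ranks $m_i$ on $Z$, which form a nilpotent representation of the quiver at every point. This is the required lift.

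\emph{Step 3: properness.}
A point of $\phi^{-1}(0)$ over $t'\in T$ is a nilpotent quiver representation. So $\kappa(\cF_{t'})$ contains some $\kappa(S_i)$, and $t'\in\Xi_t$ by \eqref{kron}. Now $Z$ is a connected component of $\Xi_t$, and $q$ is \'etale and separated. It follows that the lift of $Z$ is a connected component of $\phi^{-1}(0)$.

Choose a normal relative compactification of $\phi$. Since $Z$ is complete, it is a whole fiber of the Stein factorization, over a point $y$ say. Let $Y'$ be an affine neighborhood of $y$ that avoids the image of the boundary, and replace $T'$ by its preimage. We obtain a proper map $\phi:T'\to Y'$ with $\phi_*\cO=\cO$ and $\phi^{-1}(y)=Z$.

\emph{Step 4: nearby fibers.}
In the analytic topology, $q$ is an open embedding near the compact set $Z$. Inside this region, choose a relatively compact neighborhood $O$ of $Z$ whose boundary misses $\Xi_t$. Since $\Xi$ is closed, $\Xi_{t'}$ misses $\partial O$ for all $t'$ near $Z$. So $Z_{t'}\subset O$. Being compact and connected, $Z_{t'}$ is contracted by the map $\phi$ to the affine variety $Y'$. Conversely, each fiber of $\phi$ maps into a class.

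Thus the fibers over an analytic neighborhood of $y$ map bijectively onto classes. For the fiber through $t'$, this property says that $q$ is injective on it and that its image is open in $\Xi_{q(t')}$. That is a constructible condition. So it holds on a Zariski neighborhood of $y$, and we shrink $Y'$ accordingly.
\end{proof}

\subsection{Proof of Theorem \ref{contraction}}
Cover $T$ by finitely many charts as in Proposition \ref{local}, and let $\widetilde T\to\widetilde Y$ be their disjoint union. The map $\widetilde T\times_T\widetilde T\to\widetilde Y\times\widetilde Y$ is proper, and its nonempty fibers are copies of classes. Let $\widetilde Y_1$ be its Stein factorization.

By the theorem on formal functions, the completed local rings of $\widetilde Y_1$ and $\widetilde Y$ at points corresponding to a class $Z$ are all equal to $H^0(\widehat T_Z,\cO)$. So both projections $\widetilde Y_1\to\widetilde Y$ are \'etale. The map $\widetilde Y_1\to\widetilde Y\times\widetilde Y$ is finite, unramified and injective, hence a closed immersion. Its image consists of the pairs of points that correspond to the same class. So $\widetilde Y_1$ is a closed \'etale equivalence relation. Let $Y$ be the quotient. The map $\widetilde T\to\widetilde Y$ descends to $f:T\to Y$, with $T\times_Y\widetilde Y=\widetilde T$. The last claim of the theorem is Lemma \ref{key}.\qed

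\section{The Plancherel theorem}\label{Pl}

\subsection{Generic duality}
\begin{prop}\label{generic}
We have $\dim Y=2d$. There is a dense open $Y^0\subset Y$, over which $f$ is smooth, such that each fiber $i:F\to T$ over $Y^0$ has the following properties.
\begin{enumerate}
\item $F$ is rational of dimension $e$. The module $S=\cF_t$ is simple and independent of $t\in F$.
\item $\Phi(S)\simeq i_*\ell$ for a line bundle $\ell$ on $F$.
\item The unit $\eta_S$ induces an isomorphism $S\otimes\RHom_F(\ell,K)\simeq\Psi(i_*K)$ for $K\in D^b(F)$. In particular $\eta_S$ is an isomorphism.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Let $T^1\subset T$ be the open set on which the resolution of \S\ref{maincomp} is an isomorphism, $\cF_t$ is simple, and $\bC^r\to\RHom(P_1,\cF_t)$ is an isomorphism. The last condition holds at $t_0$, so $T^1$ is nonempty. Two points of $T^1$ carry isomorphic modules if and only if they lie in one $\GL_r$-orbit, and each orbit is isomorphic to $\on{PGL}_r$. The orbit of $t$ is connected and lies in $\Xi_t$. By Lemma \ref{key} it is therefore equal to $Z_t\cap T^1$. A general fiber of $f$ is smooth and connected. This proves (1), and shows that $\dim Y=2d$ and that distinct general fibers carry non-isomorphic modules.

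(2) By Lemma \ref{Xi}, the image of $\Xi$ in $Y\times Y$ has finite fibers over each factor. Hence for general $t$, the support of $\Phi(S)$ lies in finitely many fibers of $f$, all of which are general. These have codimension $2d$.

The fiber of $\Phi(S)$ at $t'$ is $\RHom(S,\cF_{t'})^*$. By \eqref{serre}, $\Phi(S)$ is thus locally a complex of vector bundles in degrees $[-2d,0]$. By the acyclicity lemma, it is a Cohen--Macaulay sheaf of codimension $2d$. The ordinary fibers of this sheaf are the spaces $\Hom(S,\cF_{t'})^*$. So it is a line bundle on a Cohen--Macaulay subscheme $F'$ with support $F$. It remains to show that $F'$ is reduced at a point $t\in F\cap T^1$.

Let $v:\on{Spec}\bC[\delta]/\delta^2\to F'$ be a tangent vector at $t$. Then $M=\Psi(v_*\cO)$ is a self-extension of $S$. It splits, because $\Hom(S,M)=\Hom(\Phi S,v_*\cO)$ has dimension two. So the map $P_1^r\to M$ is obtained from the constant one by an element of $\GL_r(\bC[\delta]/\delta^2)$. This map determines the image of $v$ in the Grassmannian. By Proposition \ref{quot}(3), $v$ is tangent to the orbit, that is, to $F$.

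(3) The map is an isomorphism when $K$ is a skyscraper, since it is then a nonzero map between simple modules. The two functors of $K$ have left adjoints, namely $M\mapsto\RHom(M,S)^*\otimes\ell$ and $M\mapsto i^*\Phi M$. The induced map between these is an isomorphism on all fibers, hence an isomorphism. The last claim follows from $R\Gamma(F,\cO)=\bC$.
\end{proof}

\subsection{The Plancherel class}
For $F$ as above, the normal bundle is trivial, and we identify $i^*\omega_T$ with $\omega_F$. By Proposition \ref{generic},
\[\Psi^RS\simeq i_*(\ell\otimes\omega_F)[e],\qquad\Psi\Psi^RS\simeq S\otimes H^e(F,\omega_F).\]
The counit $\Psi\Psi^RS\to S$ is nonzero, so it is a nonzero multiple of the trace map.

\begin{lem}\label{Omega}
There is a class $\Omega\in H^e(T,\omega_T)$ whose restriction to $F$ is nonzero.
\end{lem}
\begin{proof}
The two adjunctions give a natural transformation
\[\theta_K:K\to\Psi^R\Psi K=\Phi\Psi K\otimes\omega_T[e]\to K\otimes\omega_T[e].\]
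Choose a line bundle $\cM$ on $T$ so ample that $\RHom_F(\ell,i^*\cM)$ is a nonzero vector space $E$ in degree zero. Put $\Omega=\theta_\cM\in H^e(T,\omega_T)$.

By Proposition \ref{generic}(3) and the description of the counit above, $\theta_{i_*i^*\cM}$ is, up to a nonzero scalar, the direct image of the composition
\[i^*\cM\to E\otimes\ell\otimes\omega_F[e]\to i^*\cM\otimes\omega_F[e].\]
Here the first map is the coevaluation for Serre duality on $F$, and the second is evaluation. The composition is a class in $H^e(F,\omega_F)$ with trace $\dim E\neq0$. By naturality of $\theta$ for the map $\cM\to i_*i^*\cM$, the class $\Omega|_F$ is a nonzero multiple of it.
\end{proof}

\subsection{Proof of Theorem \ref{plancherel}}
Consider the natural endomorphism of the identity of $\cC$ given by
\[z:\id\xrightarrow{\ \eta\ }\Psi\Phi\xrightarrow{\ \Omega\ }\Psi(\Phi\otimes\omega_T[e])=\Psi\Psi^R\to\id.\]
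On the module $S$, all three maps are isomorphisms. So it suffices to show that $z$ acts on all modules by a single scalar. That scalar is then nonzero, so $z$ is invertible on $\cC$, and $\eta$ has a left inverse.

The map $z_{P_0}$ is right multiplication by an invariant section of $\cA[u^{-1}]$. If nonzero, this section equals $u^kc$, where $c$ has a nonzero symbol $\bar c\in\cO(X)$ of weight $-k$. Let $\varphi,\psi:P_j\to P_0$ be homogeneous maps of lattices. By naturality, $c$ commutes with $\varphi\psi^{-1}$ on the open set where $\psi$ is invertible. For $j\gg0$, the symbols of these elements generate the function field of $X$. So $\bar c$ is Poisson central, hence constant, and $k=0$.

Applying the same argument to $z-\bar c$, we see that $z_{P_0}$ is a scalar. For $j\gg0$ the module $P_j$ embeds in $P_0$, and every module is a quotient of a sum of such $P_j$. Hence $z$ is this scalar on every module.\qed

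\medskip

From now on we fix a left inverse $\sigma:\Psi\Phi\to\id$ of $\eta$. We write $P,V,\cV,\cU$ for the objects with index $j_0$.

\begin{cor}\label{complete}
\begin{enumerate}
\item If $M\in\cC$ and $\RHom(M,\cF_t)=0$ for all $t$, then $M=0$.
\item Every simple object of $\Nilp$ is a constituent of some $\cF_t$. Hence $V_j$ is exact and faithful on $\Nilp$ for $j\geq j_0$.
\item The functor $D^b(\Nilp)\to\cC_{nil}$ is an equivalence.
\end{enumerate}
\end{cor}
\begin{proof}
Every $M$ is a summand of $\Psi\Phi M$. This gives (1). Together with Lemmas \ref{compact} and \ref{key}, it gives (2).

For (3), we first show that every map $g:P\to M$ with $M\in\cC_{nil}$ factors through an object of $\Nilp$. We have $g=\sigma_M\circ\Psi\Phi(g)\circ\eta_P$. The map $\Phi(g):\cU\to\Phi M$ factors through $\cU\otimes\cO_Z$ for some complete subscheme $Z$. So $g$ factors through $\Psi(\cU\otimes\cO_Z)$. By (2) and \eqref{proj}, this nilpotent complex lives in non-negative degrees. Hence $g$ factors through its $H^0$.

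Now let $\xi:M\to M'[i]$ be a map, with $M,M'\in\Nilp$ and $i>0$. Since $\Ext^i(P,M')=0$, a surjection $P^n\to M$ lifts to the fiber of $\xi$. The lift factors through some $M''\in\Nilp$. Then $M''\to M$ is a surjection in $\Nilp$ that kills $\xi$. This effaceability proves (3).
\end{proof}

\section{Main result}\label{Main}
Put
\[\cR=f_*\sEnd(\cV).\]
This is a coherent torsion free $\cO_Y$-algebra. On a fiber $F$ over $Y^0$ we have $\cV|_F\simeq V(S)\otimes\ell^{-1}$. So $\cR$ is an Azumaya algebra of degree $\on{rk}\cV$ over $Y^0$. As $Y$ is normal, the center of $\cR$ is $\cO_Y$.

\subsection{The blocks}
By \eqref{rhoZ} and the theorem on formal functions, for $j,j'\geq j_0$ we have a map
\[\rho:\Nat(V_j|_{\Nilp},V_{j'}|_{\Nilp})\to\prod_{y\in Y}\big(f_*\sHom(\cV_j,\cV_{j'})\big)^\wedge_y.\]

\begin{prop}\label{blocks}
The map $\rho$ is an isomorphism of pseudocompact vector spaces.
\end{prop}
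\begin{proof}
By \S\ref{nat}, an element $x$ of the target is the same as a natural transformation $x_K:V_j(\Psi K)\to V_{j'}(\Psi K)$ for $K\in D_c(T)$. For $M\in\cC_{nil}$, put
\[E(x)_M=V_{j'}(\sigma_M)\circ x_{\Phi M}\circ V_j(\eta_M).\]
This is natural in $M$. In particular it agrees with $E(x)_{H^0M}$ under the identification $V_j(M)=V_j(H^0M)$. The map $E$ is continuous. Since $\sigma\eta=\id$, naturality gives $E\rho=\id$.

To prove that $\rho E=\id$, put
\[\delta_K=\sigma_{\Psi K}-\Psi(\epsilon_K):\Psi\Phi\Psi K\to\Psi K.\]
The triangle identity gives $\delta_K\circ\eta_{\Psi K}=0$, and also
\begin{equation}\label{diff}
(\rho E(x)-x)_K=V_{j'}(\delta_K)\circ x_{\Phi\Psi K}\circ V_j(\eta_{\Psi K}).
\end{equation}
On $D^b(T)$, the functor $V_{j'}\Psi\Phi\Psi$ is corepresented by $\cU'=\Phi\Phi^L\cU_{j'}$. So $\delta$ and $\eta$ correspond to maps
\[\delta':\cU_{j'}\to\cU',\qquad\eta':\cU'\to\cU_{j'},\qquad\text{with }\eta'\delta'=0.\]
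By Proposition \ref{generic}(3), $\eta'$ is an isomorphism over $Y^0$. So $\delta'$ vanishes there. Hence $\delta'$ is killed by a nonzero section $s$ of some line bundle on $T$. By \eqref{diff}, $s$ also kills $\rho E(x)-x$. But the latter is a map of vector bundles on the formal schemes $\widehat T_Z$, on which $s$ is not a zero divisor. So it vanishes.

Finally, a continuous linear bijection between pseudocompact spaces is a homeomorphism.
\end{proof}

In particular $\Nat(V,V)=\prod_y\widehat\cR_y$. By \S\ref{gabriel}, we obtain an equivalence
\begin{equation}\label{abelian}
V:\Nilp\simeq\{\cR\text{-modules of finite length}\}.
\end{equation}
It sends $\cF_t$ to the fiber $\cV_t$, which is killed by the maximal ideal of $f(t)$. Each ring $\widehat\cR_y$ is prime, so the blocks of $\Nilp$ correspond to the points of $Y$. By Corollary \ref{complete}(2), the simple $\widehat\cR_{f(t)}$-modules are exactly the constituents of $\cF_t$.

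\subsection{The functor $\bL$}
For $j\geq j_0$, define the left $\cR$-module
\[\bL(P_j)=f_*\sHom(\cV_j,\cV).\]
By Proposition \ref{blocks}, its completion pro-represents the exact functor $V_j$. So it is locally projective, and
\[\Hom_\cR(\bL P_j,VM)=\Hom(P_j,M),\qquad M\in\Nilp,\]
naturally in $P_j$ and $M$.

We apply $\bL$ termwise to bounded above complexes of sums of such $P_j$. An acyclic complex goes to a complex with no $\Ext$'s to any module of finite length, hence to an acyclic complex. We obtain a dg functor $\bL:\cC\to D^-(\cR\md)$ with
\begin{equation}\label{Ladj}
\RHom_\cR(\bL M,VM')\simeq\RHom(M,M'),\qquad M\in\cC,\ M'\in\Nilp.
\end{equation}
Define
\[\alpha=\cU\otimes^L_{f^{-1}\cR}f^{-1}(-):D_{qc}(\cR)\to D_{qc}(T).\]
Along each fiber of $f$, the bundle $\cV_j$ is formally a summand of a sum of copies of $\cV$. So $\alpha\bL P_j\simeq\cU_j$, and therefore $\alpha\bL\simeq\Phi$.

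\begin{lem}\label{finite}
For $M\in\Nilp$ we have $\bL M\simeq VM$. Each $\widehat\cR_y$ has global dimension $2d$, and $\bL$ takes values in $D^b(\cR\md)=\on{Perf}\cR$. For $M\in\cC$ and $M'\in\Nilp$, the functor $\bL$ induces an isomorphism $\RHom(M,M')\simeq\RHom(\bL M,\bL M')$.
\end{lem}
\begin{proof}
Let $M\in\Nilp$. By \eqref{Ladj} there is a canonical map $\bL M\to VM$. It induces a morphism of $\delta$-functors in $M'\in\Nilp$,
\[\Ext^i_\cR(VM,VM')\to\Ext^i_\cR(\bL M,VM')=\Ext^i_\cC(M,M'),\]
which is bijective for $i=0$. Both sides are effaceable: the left by the Artin--Rees lemma, the right by Corollary \ref{complete}(3). So it is bijective for all $i$. It follows that $\bL M\to VM$ is an isomorphism.

The last claim of the lemma is now \eqref{Ladj}. The claims about global dimension and boundedness follow from \eqref{Ladj} and \eqref{serre}.
\end{proof}

\begin{lem}\label{left}
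The functor $\bL:\cC\to\on{Perf}\cR$ has a left adjoint $\bL^L$.
\end{lem}
\begin{proof}
We first show that $\alpha$ is conservative. Put $\cE=Rf_*\sEnd(\cV)$, so that
\[Rf_*(\cV\otimes\alpha N)=\cE\otimes^L_\cR N.\]
Let $N=VM$ have finite length. The natural map $N\to H^0(\cE\otimes^L_\cR N)$ is the map $\Hom(P,M)\to\Hom(\Phi P,\Phi M)$. It is injective by Theorem \ref{plancherel}. Dually, $\Hom_{\cR^{op}}(\cE,N')\to N'$ is surjective for every right module $N'$ of finite length. Take $N'=\cR/\mathfrak m_y^n\cR$ and pass to the limit. We find that $\cR\to\cE$ splits as a map of complexes of right modules after completion at $y$, hence locally on $Y$. So every $N\in D_{qc}(\cR)$ is locally a summand of $\cE\otimes^L_\cR N$, and $\alpha$ is conservative.

For $K\in D^b(T)$, let $\alpha^L(K)$ be the $\cR$-dual of the perfect complex of right modules $Rf_*(K^\vee\otimes\cU)$. It corepresents $\RHom(K,\alpha-)$. Since $\alpha$ is conservative, these compact objects generate $D_{qc}(\cR)$. So they generate $\on{Perf}\cR$ under cones and summands \cite[Theorem 2.1]{Ne}.

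The objects $N$ for which $\RHom(N,\bL-)$ is corepresentable in $\cC$ form a thick subcategory. It contains every $\alpha^L(K)$, because
\[\RHom(\alpha^LK,\bL-)=\RHom(K,\Phi-)=\RHom(\Phi^LK,-).\]
The lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $M\in\cC$. By Lemma \ref{finite}, the counit $\bL^L\bL M\to M$ becomes an isomorphism after applying $\RHom(-,\cF_t)$, for every $t$. By Corollary \ref{complete}(1) it is an isomorphism. So $\bL$ is fully faithful.

Let $N\in\on{Perf}\cR$. The cone of $N\to\bL\bL^LN$ is killed by $\bL^L$. By \eqref{abelian} it has no $\Ext$'s to any module of finite length, so it is zero. Thus $\bL$ is an equivalence, and (1) is \eqref{abelian}.

For (2), choose a power series subring $O\subset\widehat\cO_y$ in $2d$ variables over which $\widehat\cO_y$ is finite. By \eqref{serre}, the shift $[2d]$ is a Serre functor on the derived category of $\widehat\cR_y$-modules of finite length. By \cite[Theorem 3.2]{IR}, a finite $O$-algebra with this property is a symmetric order. That is, $\widehat\cR_y$ is maximal Cohen--Macaulay and
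\begin{equation}\label{symm}
\widehat\cR_y\simeq\Hom_O(\widehat\cR_y,O)=\Hom_{\widehat\cO_y}(\widehat\cR_y,\widehat\omega_y)
\end{equation}
as bimodules. This proves (2).

We turn to (3). The reduced trace makes $\cO_Y$ a summand of $\cR$, so $Y$ is Cohen--Macaulay. The central elements on the right of \eqref{symm} are the multiples of the reduced trace by elements of $\widehat\omega_y$. Hence $\widehat\omega_y\simeq\widehat\cO_y$, and the reduced trace form on $\cR$ is perfect. In particular $Y$ is Gorenstein.

All simple $\cR$-modules have projective dimension $2d$. In characteristic zero, the center of a prime affine algebra which is finite over its center and has this property has rational singularities \cite{SV}. We apply this on affine \'etale charts of $Y$. Next, $Y$ contains no complete curve, since the preimage of such a curve would lie in one class.

Finally, put $n=\on{rk}\cV$ and $y=f(t)$. Suppose that $Y$ is smooth at $y$. Then $\cR$ is locally free at $y$ with perfect trace form, so it is Azumaya there. If $\cR$ is Azumaya at $y$, its simple module at $y$ has dimension $n$, so $\cF_t$ is simple. If $\cF_t$ is simple, it is the only simple object of its block, so $\widehat\cR_y=\on{Mat}_n(\Gamma)$ for a local algebra $\Gamma$. This algebra is finite and torsion free of rank one over the normal ring $\widehat\cO_y$, hence equal to it. So $\widehat\cO_y$ has finite global dimension, and $Y$ is smooth at $y$. The three conditions are therefore equivalent, and the proof is complete.\qed

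\appendix

\section{Contracting schemes}\label{appA}

\subsection{Equivariant sheaves}
A \emph{contracting scheme} is a quasi-projective scheme $\cS$ with a $\bG_m$-action, an equivariant ample line bundle and a function $u$ of weight one, subject to two conditions. First, $\cS_0$ is projective over an affine scheme of finite type. Second, the cohomology of every equivariant coherent sheaf on $\cS$ has weights bounded below. Morphisms are equivariant and preserve $u$.

\begin{lem}\label{gaga}
\begin{enumerate}
\item Fiber products over $\bA^1$ of contracting schemes are contracting. So are schemes that are equivariantly projective over a contracting scheme.
\item Every orbit map $\bG_m\to\cS$ extends to $\bA^1$. In particular, every nonempty closed invariant subset meets $\cS_0$.
\item Completion along $\cS_0$ is an equivalence on equivariant coherent sheaves, and on equivariant perfect complexes.
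\item A morphism $\cS\to\cS'$ is proper if $\cS_0\to\cS'_0$ is proper.
\item Every equivariant morphism between the completions of contracting schemes is algebraic.
\end{enumerate}
\end{lem}
\begin{proof}
(1) For products, resolve a sheaf by exterior products of line bundles. For projective morphisms, use the Leray spectral sequence.

(2) Otherwise the closure of the orbit is an affine curve carrying functions of arbitrarily negative weight.

(3) Since weights are bounded below, $H^i(\cG)$ and $H^i(\cG/u^n)$ agree in any given weight for $n\gg0$. So completion is fully faithful, also on derived categories. By Serre's theorems on $\cS_0$, an equivariant formal sheaf has a presentation by powers of the ample bundle. Hence it is algebraic. By (2), a complex that is perfect along $\cS_0$ is perfect.

(4) Embed $\cS$ as a dense open subset of a scheme $\overline\cS$ that is equivariantly projective over $\cS'$. Then $\cS_0$ is open and closed in $\overline\cS_0$. By (3), its complement is the special fiber of an open and closed subscheme of $\overline\cS$. This subscheme misses $\cS$ by (2), so it is empty. Hence $\overline\cS\setminus\cS$ misses $\overline\cS_0$, and is empty by (2).

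(5) The graph is algebraic by (3). Its projection to the source is proper by (4), and is an isomorphism near the special fiber. By (2) it is an isomorphism.
\end{proof}

\subsection{Algebraization}
Functions on $\cS_0$ need not lift, so $\cS$ is in general not projective over an affine scheme.

\begin{lem}\label{alg}
Let $\widehat\cS$ be a flat $u$-adic formal scheme with a $\bG_m$-action. Assume that $\cS_0$ is equivariantly projective over the spectrum of a finitely generated, positively graded algebra. Assume also that $\widehat\cS$ has an equivariant line bundle $H$ which is ample on $\cS_0$. Then $\widehat\cS$ is the completion of a contracting scheme that is flat over $\bA^1$.
\end{lem}
\begin{proof}
After replacing $H$ by a power, choose $c$ such that the sections of $H$ on $\cS_0$ of weight less than $c$ have no common zero. Let $R_l\subset H^0(\cS_0,H^l)$ be the finite dimensional subspace of weights at most $cl$. The ring $\bigoplus R_l$ is finitely generated. Replacing $(H,c)$ by a multiple, we may assume that $\on{Sym}^lR_1\to R_l$ is surjective and that $H^1(\cS_0,H^l)=0$, for all $l>0$.

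Lift a homogeneous basis of $R_1$ to $\widehat\cS$. Call its elements of weight less than $c$ the $x$'s, and those of weight $c$ the $y$'s. Let $\bP^\circ$ be the open subset of the corresponding projective space on which the $x$'s do not all vanish. Every function on the affine open set $x_i\neq0$ of $\cS_0$ has the form $g/x_i^l$ with $g\in R_l$. So $\cS_0\to\bP^\circ$ is a closed immersion.

The cohomology of $\cO(l)$ on $\bP^\circ$ is spanned by monomials $x^ay^b$ of degree $l$, where $b\geq0$ and either all $a_i\geq0$ or all $a_i<0$. There are finitely many of the first kind, and those of the second kind have weight at least $cl$. Hence the cohomology of every equivariant coherent sheaf on $\bP^\circ\times\bA^1$ has weights bounded below.

Let $F_0$ be a bihomogeneous equation of $\cS_0$, of degree $l$ and weight $w\leq cl$. On $\widehat\cS$ it equals $us$, with $s$ of weight $w-1$. Modulo $u$, the section $s$ is again a polynomial in the $x$'s and $y$'s. We repeat this step, and the process stops because weights are bounded below. Thus $F_0$ lifts to a bihomogeneous polynomial in $x,y,u$ that vanishes on $\widehat\cS$.

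These lifts cut out a contracting scheme $\cS\subset\bP^\circ\times\bA^1$. Its completion contains $\widehat\cS$ and has the same special fiber. Since $\widehat\cS$ is flat, the two are equal.
\end{proof}

\section{Quantum Quot schemes}\label{appB}
In this appendix we prove Proposition \ref{quot}.

\subsection{The formal Quot scheme}
Embed $X$ equivariantly in a projective space by $\cL$. For $l\gg0$, let $W$ be the space of restrictions to $X$ of forms of degree $l-1$. Grothendieck's construction gives an immersion of $\Quot^h$ into the Grassmannian $\Gr$ of quotients of $W^r$. It also shows that the universal quotient is the cokernel of $\cL^{-l}\otimes\cK\to(\cL^{-1})^r$, where $\cK$ is the tautological subbundle.

Lift $W$ to a graded space of maps $P_l\to P_1$. Let $\cG$ be the cokernel of $P_l\otimes\cK\to P_1^r$ over the formal neighborhood of $\Quot^h\times0$ in $\Gr\times\bA^1$. Let $J$ be the ideal of $\Quot^h\times0$ in this neighborhood.

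Let $\cF$ be a family of quotients of $P_1^r$ with Hilbert polynomial $h$, over a base on which $u$ is nilpotent. By Nakayama's lemma, $\uRHom(P_l,\cF)$ is a quotient bundle of $W^r\otimes\cO$, and $\cF$ is the pullback of $\cG$ along the resulting map. Conversely, a map to the formal neighborhood along which $\cG$ becomes flat arises in this way. So the functor of such families is the flattening functor of $\cG$.

\begin{lem}
The flattening functor of $\cG$ on $V(J^n)$ is represented by a closed subscheme $V(J_n)$.
\end{lem}
\begin{proof}
We have $J_1=J$. Suppose that $J_n$ has been found. Let $S'\to V(J^{n+1})$ be a map along which $\cG$ becomes flat. Then $J_n\cO_{S'}\subset J^n\cO_{S'}$, so the map factors through $V(JJ_n)$. Put $I=J_n/JJ_n$ and $\cG_0=\cG/J\cG$, and let
\[E=\ker(I\otimes\cG_0\to\cG/JJ_n\cG).\]
This is a coherent sheaf on $X\times\Quot^h$.

Now let $S'\to V(JJ_n)$ be arbitrary. Since $\cG$ is flat modulo $I$, the sheaf $\on{Tor}_1(\cG_{S'},\cO_{S'}/I\cO_{S'})$ is generated by the image of $E$. By the local criterion, $\cG_{S'}$ is flat if and only if $E$ maps to zero in $I\cO_{S'}\otimes\cG_0$. This means that $E\subset\ker(I\to\cO_{S'})\otimes\cG_0$.

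The sheaf $\cG_0$ is flat with projective support. So there is a smallest subsheaf $I'\subset I$ with $E\subset I'\otimes\cG_0$. It is the image of $p_*E(k)\otimes(p_*\cG_0(k))^\vee\to I$ for $k\gg0$, where $p$ is the projection to $\Quot^h$. We let $J_{n+1}$ be the preimage of $I'$ in $J_n$.
\end{proof}

\subsection{Proof of Proposition \ref{quot}}
By the lemma, the functor of families of quotients is represented by a formal scheme with an action of $\bG_m\times\GL_r$. Its locus $u=0$ represents the classical functor, so it is $\Quot^h$. Hence the formal scheme is $u$-adic.

Divide its structure sheaf by the $u$-torsion. By \eqref{chow}, Lemma \ref{alg} applies to the result, with $H$ the Pl\"ucker bundle. This gives $\cQ^h$. The $\GL_r$-action and the quotient bundle of $W^r\otimes\cO$ are algebraic by Lemma \ref{gaga}.

A quotient without $u$-torsion is a $\bC[[u]]$-point, and so lies in the flat part. This proves (1). A quotient of $P_1^r$ in $\cA\md$ has a unique lattice that is a quotient of $P_1^r$. So the nilpotent quotients correspond to the equivariant $\bC[[u]]$-points, and by Lemma \ref{gaga} to the points of $Q^h$. This proves (2). The map to $\Gr\times\bA^1$ is unramified along the special fiber, hence everywhere by Lemma \ref{gaga}(2). This proves (3).\qed

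\end{document}
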